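# Closed mean convex ancient flows in $\mathbb R^3$ need not be convex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct ancient solutions of the mean curvature flow in $\mathbb R^3$ whose slices are embedded, non convex spheres of positive mean curvature. Backwards in time they converge to a helicoid. We prove that the side of a helicoid is the only non convex region that a mean convex ancient flow of embedded spheres with bounded curvature can sweep out in $\mathbb R^3$. A limit of our flows shows that the convexity theorem of Spruck and Xiao fails once an arbitrarily slow rotation is added to the translation. We also construct closed, mean convex, non convex ancient flows of finite entropy in $\mathbb R^{n+1}$ for every $n\ge3$.

## 1. Introduction.

An interface driven only by surface tension moves so as to decrease its area as fast as possible. Suppose it is the boundary $\Sigma_t$ of a region $K_t\subset\mathbb R^{n+1}$, with outer unit normal $N$, second fundamental form $\mathcal S$ and mean curvature $H=\operatorname{div}N$. Its motion is then the mean curvature flow
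$$\partial_tp=\mathbf H=-HN. \tag{1.1}$$
The flow is *mean convex* if $H>0$, and *ancient* if it exists for all sufficiently negative times. If it is both, the regions $K_t$ increase as $t\to-\infty$, and we call $\Omega=\bigcup_tK_t$ the *swept region*. The translating solitons, defined by $\mathbf H=\vec e_{n+1}^{\,\perp}$, are among the simplest ancient flows.

Huisken and Sinestrari [HS] in 1999, and White [W2] in 2003, proved that the ancient flows which model singularities of closed mean convex flows are convex. It has since become clear that mean convexity often implies convexity without reference to a singularity. The main result of this kind for surfaces is the following.

**Theorem 1** (Spruck and Xiao [SX]). *A complete two-sided translating soliton in $\mathbb R^3$ with $H\ge0$ is convex.*

Martínez, Martínez-Triviño and dos Santos [MMS] extended it to a class of $[\varphi,\vec e_3]$-minimal surfaces, the equilibria $\mathbf H=\dot\varphi\,\vec e_3^{\,\perp}$ of a vertical conservative force. For general mean convex ancient flows, convexity is known under noncollapsing (Haslhofer and Kleiner [HK]) and under volume or pinching conditions (Langford [La]; Lee, Naff and Zhu [LNZ]). In the parallel theory of the three-dimensional Ricci flow no such condition is needed: every complete ancient solution has nonnegative curvature [Ch].

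In the opposite direction, Mramor and Payne [MP] found mean convex, non convex ancient flows coming out of minimal hypersurfaces. Dávila, del Pino and Wei [DPW] recently found non convex entire translating graphs in high dimensions. None of these examples is compact. Closed non convex ancient flows do exist, for instance the tori of Bourni, Langford and Mramor [BLM], which are not mean convex, and, for $n\ge3$, the stacked pancakes of Mramor and Yudowitz [MY]. To our knowledge the basic question has remained open:

*Is every closed, embedded, mean convex ancient flow convex?*

We show that the answer is negative in every dimension $n\ge2$, even for spheres, and we identify the obstruction in $\mathbb R^3$. Our results are the following four theorems.

**Theorem A.** *There is a smooth mean curvature flow $\{\Sigma_t\}_{t\le0}$ of embedded spheres in $\mathbb R^3$, with $H>0$ and $\sup|\mathcal S|<\infty$, none of which is convex. It sweeps out one side of a helicoid and converges to the helicoid, smoothly on compact sets and with multiplicity one, as $t\to-\infty$.*

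*Moreover, for some $k_0>0$, every probability measure on $[-k_0,k_0]$ that charges both $[-k_0,0[$ and $]0,k_0]$ gives such a flow, and different measures give different flows.*

**Theorem B.** *For every $k\in\,]0,k_0]$ there is a properly embedded surface in an upper half-space of $\mathbb R^3$, diffeomorphic to a plane and of bounded curvature, such that*
$$\mathbf H=(\vec e_3+k\,\vec e_3\times p)^\perp ,\qquad H>0,$$
*and whose Gauss curvature is negative somewhere.*

For $k=0$ no such surface exists, by Theorem 1.

**Theorem C.** *For every $n\ge3$ there is an $O(n)$-invariant mean curvature flow $\{\Sigma_t\}_{t\le0}$ of embedded non convex spheres in $\mathbb R^{n+1}$ with $H>0$, $\sup|\mathcal S|<\infty$ and $|\Sigma_t\cap B|\le CR^n$ for every ball $B$ of radius $R$. As $t\to-\infty$ it converges to the union of a catenoid and two parallel hyperplanes.*

**Theorem D.** *Let $\{\Sigma_t\}_{t\le0}$ be a mean convex flow of embedded spheres in $\mathbb R^3$ with $\sup|\mathcal S|<\infty$. Then its swept region is either convex or one side of a helicoid.*

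In the simplest case of Theorem A, $K_t$ is a thick spiral ramp, roughly the part of one side of the helicoid inside a large double cone. Far from the axis that side looks like a slab of width $\pi$, and the rim of the ramp is a grim reaper moving inwards with unit speed. Its tail displaces the helicoid by an amount of order $e^t$. This is compatible with $H>0$ because the instability of the helicoid grows more slowly than $e^t$. The main analytic difficulty is to exclude neck pinches near the two tips of the ramp.

Several ingredients come from earlier work. Our barriers are modelled on the Angenent oval and on the pancakes of Bourni, Langford and Tinaglia [BLT]. The use of superpositions of positive solutions of the linearized equation follows Hamel and Nadirashvili [HN], who treated the Fisher–KPP equation. The area estimate is White's one-sided minimization [W1], and we combine it with local regularity as in [HK]; see also [MP].

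Section 2 describes the two regions to be swept out, and Section 3 collects the facts we need about the flow. Section 4 contains the barriers, the area and curvature estimates, and the proofs of Theorems A, B and C. Theorem D is proved in Section 5.

## 2. Geometry of the swept regions.

We write $z$ for the last coordinate of $\mathbb R^{n+1}$, $r$ for the distance to the $z$-axis, and $\rho=\sqrt{1+r^2}$. The Euclidean derivative is $D$. On a hypersurface, $\nabla$ and $\Delta$ are the intrinsic operators and $L=\Delta+|\mathcal S|^2$. The letters $c,C$ denote positive constants. The symbol $O_\infty(r^{-m})$ denotes a function of $r$ whose $i$-th derivative is $O(r^{-m-i})$ for every $i\ge0$.

**Definition 2.1.** Let $\Omega$ be a smooth domain whose boundary $M$ is minimal, has bounded curvature, and has a tubular neighbourhood of fixed width. Let $h,\psi,b$ be smooth functions on $\overline\Omega$ whose derivatives of each positive order are bounded. We call $(h,\psi,b)$ *admissible* if the following hold.

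1. The function $h$ is bounded, vanishes on $M$, and $h\ge c\operatorname{dist}(\cdot,M)$. For large $r$, $h=\sin\theta$, where $\theta\in[0,\pi]$ and, for some $a_0\in\mathbb R$,
$$D\theta=\pm\vec e_{n+1}+O(r^{-1}),\qquad |D\theta|^2=1+\frac{a_0}r+O(r^{-2}),$$
$$\langle D\theta,Dr\rangle,\ D^2\theta,\ D^3\theta=O(r^{-2}).$$
2. The function $\phi=e^\psi/|Dh|$ satisfies $L\phi=\phi$ on $M$. For large $r$, $\psi=r-\frac{n-1}2\log r+\omega$, where
$$D\omega=O(r^{-1}),\qquad \langle D\omega,Dr\rangle,\ \langle D\omega,D\theta\rangle,\ D^2\omega=O(r^{-2}).$$
3. The function $b\ge1$ is bounded and equals $1+r^{-1/4}$ for large $r$. On $M$ it satisfies $\mathcal Lb\le-c\rho^{-5/4}$, where $\mathcal L=\Delta+2\langle\nabla\log\phi,\nabla\,\cdot\,\rangle$.

A *core* of $\Omega$ is a set $\{p\in\Omega:\rho-2\log h\le R\}$ with $R\in\mathbb R$.

**Remark 2.2.** Let $\eta>0$ solve $\eta''=(1+W)\eta$ with $W=O_\infty(r^{-2})$, and suppose $\eta$ is not exponentially decaying. Then $q=\eta'/\eta$ tends to $1$, and the equation $(q-1)'+(q+1)(q-1)=W$ gives
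$$\log\eta=r+\text{const}+O_\infty(r^{-1}).$$
Subtracting two such equations shows that changing $W$ by $O_\infty(r^{-4})$ changes $\log\eta$ by a constant plus $O_\infty(r^{-3})$.

### 2.1. One side of a helicoid

In $\mathbb R^3$ we use the coordinates $(x,y,z)$ defined by $x_1+ix_2=e^{iz}(x+iy)$. Then $M=\{y=0\}$ is a helicoid and $\Omega=\{y>0\}$ is one of its sides. The screw motions $\sigma_s(x,y,z)=(x,y,z+s)$ preserve $\Omega$, and they are generated by the Killing field $X=\vec e_3+\vec e_3\times p$.

Write $x+iy=re^{i\theta}$ with $\theta\in[0,\pi]$, so that $\vartheta=\theta+z$ is the Euclidean polar angle. Let $\tilde r$ be a smooth positive function of $r$, constant near $0$ and equal to $r$ for $r\ge1$. Then $h=y/\tilde r$ satisfies item 1 of Definition 2.1 with $a_0=0$. The cores are invariant under the screw motions and compact modulo them.

On $M$ the metric is $dx^2+\rho^2dz^2$, and $|\mathcal S|^2=2\rho^{-4}$, $|Dy|=\rho$. Hence $\phi=e^{\kappa z}f(x)/\rho$ solves $L\phi=\phi$ if and only if
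$$\rho^2f''-xf'=(x^2-\kappa^2)f,\qquad\text{that is,}\qquad (f'/\rho)'=(x^2-\kappa^2)\rho^{-3}f. \tag{2.1}$$

Let $f_\kappa$ be an even solution with $f_\kappa(0)>0$. The second form of (2.1) shows that $f_0,f_0'>0$ on $]0,\infty[$. For small $|\kappa|$ we therefore have $f_\kappa>0$ on $[0,1]$ and $f_\kappa'(1)>0$, and so $f_\kappa,f'_\kappa>0$ on $[1,\infty[$. By Remark 2.2 applied to $\rho^{-1/2}f_\kappa$, we can normalize $f_\kappa$, continuously in $\kappa$, so that
$$\log f_\kappa(r)=r+\tfrac12\log r+O_\infty(r^{-1}) \tag{2.2}$$
uniformly in $\kappa$.

Let $m_\kappa(x)$ be the function whose derivative is a constant multiple of $\rho f_\kappa^{-2}$ and which satisfies $m_\kappa(+\infty)=1$, $m_\kappa(-\infty)=e^{\kappa\pi}$. It is positive and approaches its limits exponentially, and $f_\kappa m_\kappa$ also solves (2.1). Fix a smooth function $\beta(x,y)$ on $\{y\ge0\}$ equal to $\theta$ for $r\ge1$. For a probability measure $\mu$ on $[-k_0,k_0]$, put
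$$\ell_\kappa=\kappa(z+\beta)+\log\frac{f_\kappa(r)}{f_0(r)}+e^{-y}\big(\log m_\kappa(x)-\kappa\beta(x,0)\big),$$
$$\ell=\log\int e^{\ell_\kappa}\,d\mu(\kappa),\qquad \psi_0=\log\frac{f_0(r)}{\tilde r},\qquad \psi=\psi_0+\ell .$$
The Dirac measure at $0$ gives $\ell=0$.

**Proposition 2.3.** *There is a function $b=b(r)$ such that, for small $k_0$, the triple $(h,\psi,b)$ is admissible with constants independent of $\mu$. Moreover, $\sup_\Omega(|D\ell|+|D^2\ell|)\to0$ as $k_0\to0$, uniformly in $\mu$.*

*Proof.* On $M$ we have $e^\psi/|Dh|=\rho^{-1}\int e^{\kappa z}f_\kappa m_\kappa\,d\mu$, which solves $L\phi=\phi$.

For $r\ge1$, $\ell_\kappa$ is the sum of $\kappa\vartheta$, a term $O_\infty(r^{-1})$, and a term that decays exponentially with all its derivatives. Since
$$|D\vartheta|=r^{-1},\quad \langle D\vartheta,Dr\rangle=0,\quad \langle D\vartheta,D\theta\rangle=r^{-2},\quad D^2\vartheta=O(r^{-2}),$$
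each $\ell_\kappa$ satisfies the bounds required of $\omega$. With respect to the probability measure $e^{\ell_\kappa-\ell}d\mu$, the vector $D\ell$ is the mean of $D\ell_\kappa$, and $D^2\ell$ is the mean of $D^2\ell_\kappa$ plus the covariance of $D\ell_\kappa$. So $\ell$ satisfies the same bounds, and its higher derivatives are bounded for the same reason. With (2.2) this proves item 2.

The last assertion follows from this uniform decay, because $\ell_\kappa-\kappa z$ is a function of $(x,y)$ that tends to $0$ in $C^2_{\rm loc}$ as $\kappa\to0$.

When $\ell=0$ we have $\mathcal Lb=\rho f_0^{-2}(f_0^2b'/\rho)'$. For $b=1+r^{-1/4}$ this is asymptotic to $-\frac12r^{-5/4}$, so $f_0^2b'/\rho$ is negative with negative derivative for large $x$. Extend it to an odd function on $\mathbb R$ with negative derivative, and integrate to obtain an even function $b$. This gives item 3 for $\ell=0$. A general $\ell$ adds the term $2\langle\nabla\ell,\nabla b\rangle$ to $\mathcal Lb$. Its size is at most $C\sup|D\ell|\,\rho^{-5/4}$, so item 3 persists for small $k_0$. $\square$

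Let $k_-$ and $k_+$ be the minimum and the maximum of the support of $\mu$. The function $X\ell$ is the mean of $\kappa$ for $e^{\ell_\kappa-\ell}d\mu$, and $\ell_\kappa-\kappa z$ is uniformly bounded. Therefore
$$k_-\le X\ell\le k_+,\qquad X\ell\to k_\pm\ \text{ as } z\to\pm\infty,\ \text{ uniformly in }(x,y). \tag{2.3}$$

### 2.2. A catenoid between two hyperplanes

Let $n\ge3$. The catenoid of neck radius $n$ is $\{r\ge n,\ |z|=\zeta(r)\}$, where
$$\zeta(r)=\int_n^r\big((s/n)^{2n-2}-1\big)^{-1/2}ds=\zeta_\infty-c_nr^{2-n}+O_\infty(r^{4-3n}).$$
It satisfies $|\mathcal S|^2\le(n-1)/n<1$. Consider the contractible, non convex domain
$$\Omega=\{|z|<\zeta_\infty+\pi\}\setminus\{r\ge n,\ |z|\le\zeta(r)\}.$$

**Proposition 2.4.** *This domain has an $O(n)$-invariant admissible triple, and its cores are compact.*

*Proof.* For large $r$ put $\theta=\pi(|z|-\zeta)/(\zeta_\infty+\pi-\zeta)$. It satisfies the estimates of item 1, with $a_0=-2c_3/\pi$ if $n=3$ and $a_0=0$ if $n\ge4$. Extend $\sin\theta$ to an invariant defining function $h$ of $\Omega$. The cores are then compact.

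Let $\phi_P$ be the radial solution of $L\phi=\phi$ on the hyperplanes, and $\phi_C$ the invariant solution on the catenoid that is even in $z$. Since $|\mathcal S|^2<1$, both can be taken positive and increasing in $r$. On the catenoid the equation reads
$$\big(1-(n/r)^{2n-2}\big)\phi''+\tfrac{n-1}r\phi'=(1-|\mathcal S|^2)\phi ,$$
and its coefficients differ from those on a hyperplane by $O_\infty(r^{-4})$. By Remark 2.2 we may normalize so that
$$\log\phi_P=r-\tfrac{n-1}2\log r+O_\infty(r^{-1}),\qquad \log\phi_C=\log\phi_P+O_\infty(r^{-3}).$$
For large $r$ set
$$\psi=\log|D\theta|+\tfrac\theta\pi\log\phi_P+\big(1-\tfrac\theta\pi\big)\log\phi_C .$$
Extend $\psi$ invariantly, with boundary values $\log(\phi_P|Dh|)$ on the hyperplanes and $\log(\phi_C|Dh|)$ on the catenoid. Then item 2 holds.

On the catenoid, $b$ is constructed as in Proposition 2.3, using the arclength of a meridian in place of $x$. On the hyperplanes we treat $r^{n-1}\phi_P^2b'$ in the same way, prescribing $b'=-\varepsilon r$ near $r=0$. Finally, we extend $b$ invariantly to $\overline\Omega$. $\square$

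## 3. Background on mean convex flows.

For a unit vector $e$ and a symmetric bilinear form $B$, let $\operatorname{tr}_eB=\operatorname{tr}B-B(e,e)$. For a smooth function $w$, let
$$Q[w]=-\operatorname{tr}_eD^2w,\qquad e=Dw/|Dw|.$$
At a critical point of $w$, an inequality for $Q[w]$ is required to hold for every unit vector $e$. With this convention, a strict inequality on a compact set survives small changes of $Dw$ and $D^2w$. Also, $Q[\gamma(w)]=\gamma'(w)Q[w]$ wherever $\gamma'(w)>0$.

At a regular point, $Q[w]=H|Dw|$, where $H$ is the mean curvature of the boundary of the superlevel set. The *arrival time* $u$ of a closed embedded mean convex flow is defined by $\Sigma_t=\{u=t\}$. It satisfies $Du=-N/H$ and $Q[u]=1$.

**Lemma 3.1.** *Along a closed flow, $\max_{\Sigma_t}w-t$ is nonincreasing while $Q[w]<1$ on $\Sigma_t$, and $\min_{\Sigma_t}w-t$ is nondecreasing while $Q[w]>1$ on $\Sigma_t$.*

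*Proof.* We have $(\partial_t-\Delta)w=-\operatorname{tr}_ND^2w$, and $Dw\in\mathbb RN$ at an extremum of $w|_{\Sigma_t}$. Apply the maximum principle. $\square$

We use the following standard facts (see [E]).

- The function $H$ solves $\partial_tf=Lf$, and so does $\langle X,N\rangle$ for any Killing field $X$.
- A closed flow continues as long as $|\mathcal S|$ is bounded. If $|\mathcal S|\le C$ initially, then $|\mathcal S|\le2C$ for a time depending only on $C$.
- A bound for $|\mathcal S|$ gives interior bounds for all its derivatives. Hence pointed flows with bounded curvature subconverge smoothly to a complete connected flow.

White's local regularity theorem [W3], combined with the localized monotonicity formula (see [E, Chapters 4 and 5]), gives the following statement.

**Theorem 3.2.** *Let $\Sigma^i_t$, $-1\le t\le0$, be smooth closed embedded flows. Suppose there is a hyperplane $P$ such that $\limsup_i|\Sigma^i_{-1}\cap B|\le|P\cap B|$ for every ball $B$. Then $|\mathcal S|$ is bounded on $\Sigma_0^i\cap B_1(0)$, uniformly in $i$.*

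**Lemma 3.3.** *Suppose a closed embedded mean convex ancient flow with bounded curvature sweeps out a smooth domain $\Omega$. Then $\Sigma_t\to\partial\Omega$ as $t\to-\infty$, smoothly on compact sets and with multiplicity one.*

*Proof.* Each compact subset of $\Omega$ lies inside $K_t$ for $t\ll0$. So, within a fixed ball, $\Sigma_t$ is arbitrarily close to $\partial\Omega$ for $t\ll0$. By the curvature bound, its tangent planes are then almost parallel to those of $\partial\Omega$.

All points of $\Omega$ close enough to a compact piece of $\partial\Omega$ lie on such slices. Hence $u$ is strictly monotone on short normal segments issuing from that piece, and it tends to $-\infty$ at their feet. Each segment therefore meets $\Sigma_t$ exactly once for $t\ll0$. The interior estimates give smooth convergence. $\square$

## 4. Construction of the ancient flows.

### 4.1. Barriers

Let $(h,\psi,b)$ be admissible, let $a=a_0+n-1$, and let $A$ be a large constant. Define the following functions of $(p,t)$:
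$$\tau=A+\rho-2(t+\psi),\qquad g_\pm=-\frac a2\log\tau\mp b\,\tau^{-1/2},$$
$$\Psi_\pm=t+\psi+g_\pm,\qquad G_\pm=h-e^{\Psi_\pm}.$$
We use them only where $\tau\ge A/2$. There $G_\pm$ is decreasing in $t$. The equation $G_\pm=0$ is equivalent to
$$\tau+a\log\tau\pm2b\,\tau^{-1/2}=A+\rho-2\log h. \tag{4.1}$$
For large $A$, the left side has $\tau$-derivative in $[\frac12,2]$ on $[A/2,\infty[$. So (4.1) has a unique solution $\tau_\pm(p)>A/2$, which is smooth on $\Omega$ and satisfies $\tau_\pm\ge\rho/2$. It is large exactly outside large cores. Put
$$U_\pm=\tfrac12(A+\rho-\tau_\pm)-\psi .$$
Then $G_\pm(p,t)$ has the sign of $U_\pm(p)-t$, and
$$0<U_+-U_-\le C\tau_+^{-1/2}. \tag{4.2}$$

**Proposition 4.1.** *Outside some core, which depends only on $A$ and on the constants of Definition 2.1, we have*
$$Q[U_-]<1<Q[U_+]<2,$$
*and $|DG_\pm|\ge c$ at $(p,U_\pm(p))$. In particular, the level sets of $U_\pm$ are regular and have uniformly bounded curvature there.*

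*Proof.* Fix a sign and drop the subscript. We work at a point $(p,t)$ with $t=U(p)$, so that $e^\Psi=h$, and we may take $\tau$ as large as we wish. We have
$$\Psi_t=1+g_t,\qquad g_t=\frac a\tau\mp b\,\tau^{-3/2},\qquad DU=\frac{DG}{h\Psi_t}. \tag{4.3}$$
Hence $Q[U]=\mathcal M/\Psi_t$, where $\mathcal M=-h^{-1}\operatorname{tr}_eD^2G$ and $e=DG/|DG|$. Since $D^2G$ is bounded, it suffices to show that $|DG|\ge c$, and that $\mathcal M-\Psi_t$ is small and has the sign $\pm$.

*Case 1: $h\le\tau^{-2}$.* Let $\bar p$ be the point of $M$ nearest to $p$. Then $|p-\bar p|=O(h)$, and $|DG|=|Dh|(\bar p)+O(h)\ge c$.

Near $p$ the level set is $\{h=\varepsilon f\}$, where $\varepsilon=h(p)$ and $f=e^{\Psi}/\varepsilon$ has bounded derivatives. As $\varepsilon$ varies, these hypersurfaces form a variation of $M$ with inward normal speed $f/|Dh|$. Since $M$ is minimal, the mean curvature at $p$ is $\varepsilon L(f/|Dh|)(\bar p)+O(\varepsilon^2)$. Using $L\phi=\phi$, we get
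$$\mathcal M-\Psi_t=\frac{L(\phi e^g)}{\phi e^g}-1-g_t+O(h)=(\mathcal L-\partial_t)g+|\nabla g|^2+O(\tau^{-2}),$$
where the expressions on the right are evaluated at $\bar p$.

On $M$, for large $r$, each of $\nabla\rho$, $\nabla\psi$, $\nabla\log\phi$ equals $Dr+O(r^{-1})$, and $\Delta\rho,\Delta\psi=O(r^{-1})$. Thus
$$(\mathcal L-\partial_t)\tau=\mathcal L\rho-2\mathcal L\psi+2=O(\rho^{-1}).$$
We also have $|\nabla\tau|\le C$, $|\nabla b|\le C\rho^{-5/4}$ and $\rho\le2\tau$. It follows that
$$\mathcal M-\Psi_t=\mp\tau^{-1/2}\mathcal Lb+O(\tau^{-1}\rho^{-1}).$$
The first term has the sign $\pm$ and size at least $c\,\tau^{-1/2}\rho^{-5/4}$. It dominates the error, because $\rho^{1/4}\tau^{-1/2}\to0$.

*Case 2: $h\ge\tau^{-2}$.* By (4.1), $r$ is large and $\tau=r+O(\log r)$. From $D\tau=-Dr+O(r^{-1})$ and $D^2\tau=O(r^{-1})$ we obtain
$$Dg=\Big(\tfrac12g_t\pm\tfrac14\tau^{-1/2}r^{-5/4}\Big)Dr+O(r^{-2}),\qquad D^2g=O(r^{-2}).$$
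Therefore $D\Psi=Dr+O(r^{-1})$ and, up to errors $O(r^{-2})$,
$$\langle D\Psi,D\theta\rangle=0,\qquad D^2\Psi=D^2r,\qquad |D\Psi|^2=1-\tfrac{n-1}r+g_t\pm\tfrac12\tau^{-1/2}r^{-5/4}. \tag{4.4}$$
Now $DG=\cos\theta\,D\theta-\sin\theta\,D\Psi$ has length $1+O(r^{-1})$, and
$$\mathcal M=\operatorname{tr}_e\big(d\theta^2+d\Psi^2+D^2\Psi\big)-\cot\theta\,\operatorname{tr}_eD^2\theta .$$

Let $e_1=D\theta/|D\theta|$. The function $\operatorname{tr}_{e_1}D^2\theta$ vanishes on $M$ by minimality, and its gradient is $O(r^{-2})$. Since $e$ is within $O(h)$ of $e_1$ or $-e_1$, we get $\operatorname{tr}_eD^2\theta=O(hr^{-2})$. So the last term of $\mathcal M$ is $O(r^{-2})$.

The vector $e$ is within $O(r^{-1})$ of the kernel of $D^2r$, so $\operatorname{tr}_eD^2\Psi=\frac{n-1}r+O(r^{-2})$. Finally, $e$ lies in the plane spanned by the almost orthogonal vectors $D\theta$ and $D\Psi$. With $\alpha=\langle e,e_1\rangle^2\in[0,1]$, this gives
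$$\mathcal M=(1-\alpha)|D\theta|^2+\alpha|D\Psi|^2+\tfrac{n-1}r+O(r^{-2}).$$
By (4.3), (4.4) and $a/r-a/\tau=O(r^{-2}\log r)$,
$$\mathcal M-\Psi_t=\pm\Big((1-\alpha)\,b\,\tau^{-3/2}+\tfrac\alpha2\,\tau^{-1/2}r^{-5/4}\Big)+O(r^{-2}\log r).$$
The expression in parentheses is at least $c\,r^{-7/4}$, which completes the proof. $\square$

For the helicoid the cores are not compact, and the barriers have to be continued across them. Since $\tau_\pm$ does not depend on $\psi$, we can write $U_\pm=V_\pm-\ell$, where
$$V_\pm=\tfrac12(A+\rho-\tau_\pm)-\psi_0$$
is screw invariant and independent of $\mu$. The functions $V_\pm$ are bounded on each core and satisfy $V_\pm\le C-\tau_\pm/2$.

**Lemma 4.2.** *If $A$ is large enough, then $Q[V_+]>0$ on the whole side $\Omega$ of the helicoid.*

*Proof.* The level set $\{V_+=t\}$ is the zero set of $G=y-e^F$, where $F(r,t)=t+\log f_0(r)+g_+$ and $g_+$ is computed with $\ell=0$. On that set, in the orthonormal frame $(Dr,\,rD\vartheta,\,\vec e_3)$,
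$$DG=\big((1-rF_r)\sin\theta,\ \cos\theta,\ -r\cos\theta\big),$$
$$D^2G=\begin{pmatrix}-y(F_{rr}+F_r^2)&0&-\cos\theta\\0&-yF_r/r&\sin\theta\\-\cos\theta&\sin\theta&-y\end{pmatrix}.$$
Consequently, at a regular point,
$$-y^{-1}|DG|^2\operatorname{tr}_eD^2G=P_1\,(1-rF_r)^2\sin^2\theta+P_2\,\rho^2\cos^2\theta,$$
where
$$P_1=1+\frac{F_r}r,\qquad P_2=F_{rr}+F_r^2+\frac{1-rF_r}{\rho^2}.$$
Without the term $g_+$ we would have $P_1\ge1$ because $f_0'\ge0$, and $P_2=1$ by (2.1). The quantities $\partial_rg_+$, $r^{-1}\partial_rg_+$ and $\partial_r^2g_+$ are $O(A^{-1/2})$. So $P_1,P_2\ge\frac12$ for large $A$, and $Q[V_+]>0$ at regular points.

At a critical point, $\theta=\pi/2$ and $rF_r=1$. There $D^2V_+$ is a positive multiple of $D^2G=-r(P_2\,dr^2+d\theta^2)$. This form is negative semidefinite of rank two, so its trace on every plane is negative. $\square$

We now fix $A$. In the helicoid case we assume from here on that $k_-<0<k_+$.

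**Proposition 4.3.** *Let $\Omega$ be the domain of Section 2.1, with $k_0$ small, or that of Section 2.2. There are smooth functions $u_\pm$ on $\Omega$, a core $Z$ and constants $C_0,C_1,C_2,T_1$ such that:*

1. *$u_-\le u_+\le u_-+C_0$ on $\Omega$, and $u_\pm=U_\pm$ outside $Z$;*
2. *$Q[u_-]<1<Q[u_+]<C_1$ on $\{u_-<-T_1\}$;*
3. *for $t<-T_1$, the set $\{u_+\ge t\}$ is compact and is bounded by a smooth sphere on which $Du_+\neq0$ and $|\mathcal S|\le C_2$.*

*Proof.* Consider first the helicoid. Take $T_0$ so large that the sets $\{V_\pm\le-T_0\}$ miss the core of Proposition 4.1. That proposition applies in particular with $\ell=0$. Choose smooth functions $\gamma_\pm$, equal to the identity on $]-\infty,-T_0-1]$, such that:

- $\gamma_+'\ge1$, and $\gamma'_+$ is a large constant on $[-T_0,\infty[$;
- $0\le\gamma_-'\le1$, and $\gamma'_-=0$ on $[-T_0,\infty[$.

By Proposition 4.1 and Lemma 4.2, $Q[\gamma_+(V_+)]>1$ on $\Omega$. Also $Q[\gamma_-(V_-)]<1$ on $\Omega$. This follows from Proposition 4.1 where $\gamma_-'>0$, and elsewhere $\gamma'_-=\gamma''_-=0$.

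Define $u_\pm=\gamma_\pm(V_\pm)-\ell$, and let $Z$ be a core containing both sets $\{V_\pm\ge-T_0-1\}$. Item 1 follows from (4.2). Item 2 holds outside $Z$ by Proposition 4.1. It holds on $Z$ after decreasing $k_0$, because $Z$ is compact modulo screw motions and $D\ell$, $D^2\ell$ are uniformly small.

By (2.3), $\ell\ge c|z|-C$, so the sets $\{u_+\ge t\}$ are compact. On $Z\cap\{u_+=t\}$ we have $|z|\to\infty$ as $t\to-\infty$. There $|Xu_+|=|X\ell|\ge c$, while $|X|$ and $|D^2u_+|$ are bounded. Together with Proposition 4.1, this gives $Du_+\ne0$ and $|\mathcal S|\le C_2$ on all sufficiently low level sets.

For the domain of Section 2.2 take $u_\pm=U_\pm$. The same conclusions follow from Proposition 4.1, since the cores are compact and $U_\pm\le C-\tau_\pm/2$.

In both cases the gradient flow of $u_+$ retracts the contractible domain $\Omega$ onto $\{u_+\ge t\}$. So the boundary of this set is a homology sphere. It is a sphere because it is two-dimensional in the first case, and rotationally invariant and meeting the axis in the second. $\square$

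### 4.2. Area estimates

For integers $j>T_1$, let $\Sigma^j_t=\partial K^j_t$ be the flow that starts from $\{u_+=-j\}$ at time $-j$. We consider it for $t<t_j$, where $t_j$ is the minimum of $-T_1$ and the first singular time. It is a flow of embedded spheres, and it is mean convex because $Q[u_+]>1$. Let $u^j$ be its arrival time.

Apply Lemma 3.1 first to $u_-$. This shows that the flow stays in $\{u_-<-T_1\}$. Then apply it to $u_+$ and to $(u_++j)/C_1$. We obtain
$$u_-\le u^j\le u_+,\qquad u^j+j\ge(u_++j)/C_1. \tag{4.5}$$
Since the complement of $\{u_+\ge t\}$ is connected, it follows that
$$\{u_->t\}\subset K^j_t\subset\{u_+\ge t\}. \tag{4.6}$$
By item 3 of Proposition 4.3, there is $\delta_0>0$, independent of $j$, such that
$$|\mathcal S|\le2C_2\quad\text{on }\Sigma^j_t\text{ for }t\le-j+\delta_0. \tag{4.7}$$

**Lemma 4.4.** *For every ball $B$,*
$$|\Sigma^j_t\cap B|\le|\{u_+=t\}\cap B|+|\partial B\cap\{u_-\le t\le u_+\}|.$$

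*Proof.* The unit field $N=-Du^j/|Du^j|$ has divergence $H>0$. Apply the divergence theorem on $(B\cap\{u_+\ge t\})\setminus K^j_t$, and use (4.6). $\square$

**Lemma 4.5.** *There are a core $Z_1$ and a constant $\Lambda_0$ such that $|\mathcal S|\le\Lambda_0$ on $\Sigma^j_t\setminus Z_1$ for all $j$ and $t$.*

*Proof.* Otherwise there are points $p_i\in\Sigma^{j_i}_{s_i}$ that leave every core and satisfy $|\mathcal S|(p_i)\to\infty$. By (4.7), $s_i\ge-j_i+\delta_0$. Since $U_-(p_i)\le s_i\le U_+(p_i)$, we have $d_i:=\tau(p_i,s_i)^{-1/2}\to0$.

In a neighbourhood of $(p_i,s_i)$ of fixed size, the functions $G_\pm$ have bounded derivatives and $0\le G_+-G_-\le Cd_i$. At $(p_i,s_i)$ we have $G_-\le0\le G_+$. We also have $|DG_\pm|\ge c$ there, by Proposition 4.1 and (4.2).

Choose $\lambda_i\to0$ with $d_i/\lambda_i\to0$ and $\lambda_i|\mathcal S|(p_i)\to\infty$. After passing to a subsequence, the two functions
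$$q\mapsto\lambda_i^{-1}G_\pm(p_i+\lambda_iq,\ s_i-\lambda_i^2)$$
converge locally in $C^2$ to the same nonzero linear function. Let $P$ be its zero set. By Lemma 4.4, the flows $\lambda_i^{-1}(\Sigma^{j_i}_{s_i+\lambda_i^2t}-p_i)$ satisfy the hypothesis of Theorem 3.2. Hence $\lambda_i|\mathcal S|(p_i)$ is bounded, a contradiction. $\square$

### 4.3. Blow-up at the tips

In the helicoid case, each slice meets a fixed core near its two tips, where the barriers are not close to each other. We control the tips by comparing the flow with its own screw translates.

On $\Sigma^j_{-j}$ we have $\langle X,N\rangle=X\ell/|Du_+|$ and $H>1/|Du_+|$. So (2.3) and the maximum principle give
$$k_-H\le\langle X,N\rangle\le k_+H\quad\text{on }\Sigma^j_t. \tag{4.8}$$

Fix $z_0$ such that $X\ell\ge k_+/2$ on $\{z\ge z_0\}$, and put $c_0=k_+/(2C_1)$. Then
$$u_+(\sigma_sp)\le u_+(p)-C_1c_0s\qquad\text{for }z(p)\ge z_0,\ s\ge0. \tag{4.9}$$
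The function $\ell$ is bounded on the half-plane $\Omega\cap\{z=z_0\}$. Hence (4.2) implies
$$\varepsilon(t):=\sup\{u_+-u_-:\ z=z_0,\ u_-\le t\}\to0\quad\text{as }t\to-\infty .$$

**Lemma 4.6.** *Let $z(p)\ge z_0$ and $s>0$, and suppose $u^j$ is defined at $p$ and at $\sigma_sp$. Then*
$$u^j(\sigma_sp)\le u^j(p)-c_0s+\varepsilon(u^j(p)).$$

*Proof.* Put $t^*=u^j(p)$ and $d=u^j(p)-u^j(\sigma_sp)$, and suppose that $d<c_0s-\varepsilon(t^*)$. The flows $\Sigma^j_t$ and $\sigma_{-s}\Sigma^j_{t-d}$ are both defined for $t_0\le t\le t^*$, where $t_0=-j+\max\{d,0\}$, and they meet at $p$ at time $t^*$. Let $t$ be the first time at which they have a common point $q$ in $\{z\ge z_0\}$. Thus $u^j(q)=t$ and $u^j(\sigma_sq)=t-d$.

Since $u_+(\sigma_sq)\ge-j$, (4.9) gives $u_+(q)+j\ge C_1c_0s$. By (4.5), $t\ge-j+c_0s>t_0$.

If $z(q)=z_0$, then (4.5) and (4.9) give
$$t-d\le u_+(q)-c_0s\le t+\varepsilon(t^*)-c_0s,$$
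contrary to the assumption on $d$. So $z(q)>z_0$.

The two flows therefore touch at $q$ at time $t$, and are disjoint near $q$ at earlier times. This contradicts the strong maximum principle. $\square$

The same argument applies to the end $z\to-\infty$, with $X$ and $k_+$ replaced by $-X$ and $|k_-|$.

**Theorem 4.7** (Curvature estimate). *For both domains there are $T\ge T_1$ and $\Lambda$ such that, for every $j>T$, the flow $\Sigma^j_t$ exists on $[-j,-T[$ and satisfies $|\mathcal S|\le\Lambda$ there.*

*Proof.* It suffices to prove the bound for $t<\min\{t_j,-T\}$. For the domain of Section 2.2 the core $Z_1$ is compact, so by (4.5) it misses $\Sigma^j_t$ for $t\ll0$. Lemma 4.5 then gives the result.

For the helicoid, suppose that no pair $T,\Lambda$ works, and fix $\Lambda>\max\{\Lambda_0,2C_2\}$. Then there are flows $\Sigma^{j_i}$ on which $|\mathcal S|$ first reaches the value $\Lambda$ at times $s_i\to-\infty$, at points $p_i$. By (4.7) and Lemma 4.5, $s_i\ge-j_i+\delta_0$ and $p_i\in Z_1$. Since $u_-(p_i)\le s_i$, we have $|z(p_i)|\to\infty$. We assume $z(p_i)\to+\infty$, the other case being symmetric.

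Apply $\sigma_{-z(p_i)}$ and shift $s_i$ to $0$. A subsequence converges to a complete flow on $]-\delta_0,0]$ with $H\ge0$ and $|\mathcal S|\le\Lambda$. The value $\Lambda$ is attained at time $0$, at a point $p_\Lambda$ of the compact set $Z_1\cap\{z=0\}$. We claim that this flow satisfies
$$0\le c_0H\le\langle X,N\rangle. \tag{4.10}$$
Where $H=0$, this follows from (4.8). Near a point with $H>0$ and $t<0$, the limit flow foliates an open set. On that set the translated arrival times converge smoothly to a function $\hat u$ with $D\hat u=-N/H$. Lemma 4.6 gives $\hat u\circ\sigma_s\le\hat u-c_0s$ for small $s>0$, and differentiating at $s=0$ gives (4.10). By continuity it also holds at $t=0$.

Now dilate the slice $t=0$ by the factor $\Lambda$ about $p_\Lambda$, and let $\Lambda\to\infty$. By the interior estimates, a subsequence converges smoothly to a complete oriented surface with $|\mathcal S|=1$ at the origin. We may also assume $p_\Lambda\to p_\infty$. By (4.10), the limit surface is minimal and satisfies $\langle X(p_\infty),N\rangle\ge0$, where $X(p_\infty)\ne0$. But a complete minimal surface in $\mathbb R^3$ whose Gauss map omits an open set is flat (Osserman [O]). This is a contradiction. $\square$

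**Lemma 4.8.** *For every core $Z'$ there is $c>0$ such that $H\ge c$ on $\Sigma^j_t\cap Z'$ whenever $-j+C_0+2\le t<-T$.*

*Proof.* Suppose $H(p_i,s_i)\to0$ along a sequence of such points. By the strong maximum principle, any limit of the flows based at $(p_i,s_i)$ is static. So the length of the trajectory of $p_i$ during $[s_i-C_0-1,s_i]$ tends to $0$.

On the other hand, $t\le u_+\le t+C_0$ on $\Sigma^j_t$, so $u_+$ increases by at least $1$ along this trajectory. This is impossible, since $Du_+$ is bounded on a fixed neighbourhood of $Z'$. $\square$

### Proof of Theorems A and C

By (4.6), $u^j$ is defined on any given compact subset of $\{u_+<-T\}$ for large $j$. Since $Du^j=-N/H$, Theorem 4.7 gives $|Du^j|\ge1/(\sqrt n\Lambda)$. Together with Lemma 4.8, it also bounds each derivative of positive order of $u^j$ on each core, in the range of times of that lemma.

A subsequence therefore converges smoothly on compact subsets of $\{u_+<-T\}$ to a function $u$ with
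$$Q[u]=1,\qquad Du\ne0,\qquad u_-\le u\le u_+ .$$
For $t<-T-C_0$, the spheres $\Sigma^j_t$ lie in the compact set $\{t\le u_+\le t+C_0\}$. So they converge smoothly, with multiplicity one, to $\Sigma_t=\{u=t\}$. This is an ancient flow of embedded spheres with $H=1/|Du|>0$ and $|\mathcal S|\le\Lambda$.

By (4.6) it sweeps out $\Omega$, and by Lemma 3.3 it converges to $M$. Since $\Omega$ is not convex, all sufficiently early slices are non convex. We restrict to those slices and translate time.

For the helicoid, $u-(V_+-\ell)\to0$ along each horizontal ray in $\Omega$ issuing from the axis, by (4.2). On such a ray $\ell\to\log\int e^{\kappa\vartheta}d\mu(\kappa)$. Thus the flow determines the Laplace transform of $\mu$ up to a constant factor, and hence determines the probability measure $\mu$. This proves Theorem A.

For the domain of Section 2.2, the argument of Lemma 4.4 gives $|\Sigma_t\cap B|\le|\Sigma_{t'}\cap B|+|\partial B|$ for $t'<t$. Letting $t'\to-\infty$, we get $|\Sigma_t\cap B|\le|M\cap\overline B|+|\partial B|\le CR^n$. This proves Theorem C. $\square$

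### Proof of Theorem B

Take $\mu=\frac12(\delta_k+\delta_{-k})$, and let $u$ be as above. By (4.8), $Xu\ge-k$. So $u(\sigma_sp)+ks$ is nondecreasing in $s$ for large $s$. It stays within a fixed distance of $V_+(p)-kz(p)$, because $\ell-k|z|$ is bounded.

By the derivative bounds on cores, $u\circ\sigma_s+ks$ converges smoothly on compact subsets of $\Omega$ as $s\to\infty$. The limit $\hat u$ satisfies $Q[\hat u]=1$ and $X\hat u=-k$. Hence $\hat u=v(x,y)-kz$, with $v-V_+$ bounded.

The surface $\Sigma=\{\hat u=0\}=\{kz=v(x,y)\}$ is diffeomorphic to the half-plane $\{y>0\}$. The superlevel sets of $v$ are compact in that half-plane, so $\Sigma$ is properly embedded and $z$ is bounded above on it. It satisfies $|\mathcal S|\le\Lambda$ and $\langle X,N\rangle=kH>0$.

The surfaces $\{\hat u=t\}$ are all congruent to $\Sigma$. By the proof of Lemma 3.3 they converge to the helicoid as $t\to-\infty$, so $\Sigma$ has points of negative Gauss curvature.

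Finally, the dilated surface $k^{-1}\Sigma$ satisfies $\mathbf H=-(\vec e_3+k\,\vec e_3\times p)^\perp$. A half-turn about the $x_1$-axis gives the surface in the statement. $\square$

## 5. A characterization of the helicoid.

We will use two results on minimal surfaces in $\mathbb R^3$.

**Theorem 5.1** (Rosenberg [R]; see also [BJO]). *A connected, complete, embedded minimal surface of bounded curvature is properly embedded. Two disjoint, connected, complete minimal surfaces of bounded curvature are parallel planes.*

**Theorem 5.2** (Meeks, Pérez and Ros [MPR]). *A connected, properly embedded minimal surface of genus zero is a plane, a helicoid, a catenoid or one of Riemann's examples.*

### Proof of Theorem D

Assume that the swept region $\Omega$ is not convex.

**Claim 5.3.** *The region $\Omega$ is either one side of a helicoid or the side of a catenoid that contains its axis.*

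*Proof.* The slices are embedded and have bounded curvature. So, for some $t_i\to-\infty$, they converge to a lamination whose support is $\partial\Omega$.

Any pointed limit of the flows $\Sigma_{t_i+t}$ with bounded base points is contained in $\partial\Omega$ at all times. If it had $H>0$ somewhere, it would sweep out an open subset of $\mathbb R^3$ contained in $\partial\Omega$, which is impossible. Hence the leaves are complete minimal surfaces of bounded curvature.

They cannot all be planes, since $\Omega$ would then be convex. By Theorem 5.1, $M=\partial\Omega$ is a connected, nonflat, properly embedded surface, and $\Omega$ is one of its sides. By Lemma 3.3, every compact piece of $M$ embeds in a sphere. So $M$ has genus zero and Theorem 5.2 applies.

Since $\Omega$ is an increasing union of balls, $H_1(\Omega)=0$. This excludes the outer side of a catenoid. It also excludes both sides of a Riemann example. Indeed, its horizontal circles are nontrivial in $H_1(M)\cong H_1(\overline\Omega)\oplus H_1(\mathbb R^3\setminus\Omega)$. The discs they bound change side at each planar end, so both summands are nonzero. $\square$

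It remains to exclude $M=\{r=\cosh z\}$ and $\Omega=\{r<\cosh z\}$. Suppose we are in this case, and let $\mathcal N=\{p\in\Omega:\operatorname{dist}(p,M)\le\delta\}$, where $\delta<\operatorname{dist}(K_0,M)$ is small.

**Claim 5.4.** *There is $c>0$ such that, for $t\ll0$, the part of $\Sigma_t\cap\mathcal N$ over $M\cap\{r\le2c|t|\}$ is a single normal graph of height at most $e^{ct}$.*

*Proof.* Consider any sequence of points of the flow whose distances to $M$ tend to $0$. A pointed limit flow touches a static catenoid or plane from one side. By the strong maximum principle it coincides with that surface at all earlier times.

So the following holds if $\delta$ is small. The sheet through a point of $\Sigma_t\cap\mathcal N$ lying over $x\in M$ is, during $[t-2,t]$, the graph of a positive function with small $C^3$ norm over the intrinsic disc of radius $2$ about $x$. As in Lemma 3.3, each normal segment of $\mathcal N$ meets $\Sigma_t$ at most once. Let $w(x,t)$ be the height of the intersection, when it exists.

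Since $0$ also solves the graph equation, these graph functions solve a linear uniformly parabolic equation with bounded coefficients. The Harnack inequality gives $B>0$ such that
$$w(x',t-1)\le e^Bw(x,t)\quad\text{whenever } d_M(x,x')\le1\text{ and }e^Bw(x,t)<\delta. \tag{5.1}$$

On $M\cap\{r\le3\}$, Lemma 3.3 shows that $w$ is defined for $t\ll0$. There it solves $\partial_tw=L_tw$, where the coefficients of $L_t$ converge to those of $L$. The function $\xi=\frac1r-\frac13$ vanishes on the boundary of this set and satisfies $L\xi=r^{-3}-\frac23r^{-4}>0$ on all of it. Hence $L_t\xi\ge\lambda\xi$ for some $\lambda>0$ and all $t\ll0$.

By the maximum principle, $e^{-\lambda t}\min(w/\xi)$ is nondecreasing in $t$. So at each time $t\ll0$ there is a point with $r\le3$ at which $w\le Ce^{\lambda t}$.

Take $m=\lceil3c|t|\rceil$, start from such a point at time $t+m$, and apply (5.1) $m$ times. For small $c$ and $t\ll0$ we obtain
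$$w(\cdot,t)\le Ce^{\lambda t+(\lambda+B)m}\le e^{ct}\quad\text{on } M\cap\{r\le2c|t|\}.\qquad\square$$

By Claim 5.4, for $t\ll0$ the set
$$\Gamma_t=(\Sigma_t\setminus\mathcal N)\cap\{r\le c|t|\}$$
is a compact piece of $\Sigma_t$ whose boundary lies in $\{r=c|t|\}$. It contains a point of the axis, and $|z|\le C|t|$ at that point because the speed is bounded. For each $R$, the set $(\Omega\setminus\mathcal N)\cap\{|z|\le R\}$ is relatively compact in $\Omega$. Therefore
$$\min_{\Gamma_t}|z|\to\infty\quad\text{as }t\to-\infty. \tag{5.2}$$
In particular, $(\partial_t-\Delta)|z|=0$ on $\Gamma_t$ for $t\ll0$. Consider
$$E=e^{c^2t/4}\Big(\cosh\frac{cx_1}2+\cosh\frac{cx_2}2\Big).$$
Its Euclidean Hessian is nonnegative and has trace $\partial_tE$. Hence $(\partial_t-\Delta)E\ge0$ along the flow. We have $E\le2$ on the axis, and $E\ge\frac12e^{c^2|t|/10}$ on $\{r=c|t|\}$.

We can thus fix $t_0\ll0$ such that $m_0:=\min_{\Gamma_{t_0}}(|z|+E)\le C|t_0|+2$ is smaller than all values of $E$ on $\partial\Gamma_t$ for $t\le t_0$. The minimum principle on the time interval $[t,t_0]$ then gives
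$$\min_{\Gamma_t}(|z|+E)\le m_0\quad\text{for all }t\le t_0 .$$
This contradicts (5.2) and proves Theorem D. $\square$

The helicoid has cubic area growth, so Theorem D and Lemma 3.3 give the following contrast with Theorem C.

**Corollary 5.5.** *If a flow as in Theorem D satisfies $|\Sigma_t\cap B|\le CR^2$ for all $t$ and all balls $B$ of radius $R$, then its swept region is convex.*

#### Some open questions

We end with three questions. The first is whether the flows of Theorem A shrink to a round point or form a neck pinch before that. The second is for which angular speeds $k$ the surfaces of Theorem B exist. The third is which minimal surfaces can replace the helicoid in Theorem D when the slices have positive genus.
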